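\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\lk}{\overline{\kappa}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}

\title[Log Kodaira dimension and symplectic embeddings]{Log Kodaira dimension and exact symplectic embeddings of affine varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ and $B$ be symplectomorphic smooth affine varieties.
If they are surfaces, we show that they have the same log Kodaira dimension.
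In every dimension we show that $A$ has log Kodaira dimension $-\infty$ if and only if $B$ does and,
using a recent theorem of Xu, that $A$ is of log general type if and only if $B$ is.
We also show that the least $k$ for which $A$ is covered by rational curves with $k$ punctures
is a symplectic invariant.
Each of these statements comes from an inequality which holds for exact symplectic embeddings.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Kodaira dimension is defined by counting holomorphic sections, so there is no obvious reason
for a symplectic form to detect it.
For projective surfaces it is nevertheless a diffeomorphism invariant \cite{FM}.
In higher dimensions the basic result is the theorem of Koll\'ar and Ruan that uniruledness
is a symplectic invariant (\cite{Ko2}, \cite{Ru}). See \cite{Wu} for recent work on projective threefolds.

A smooth affine variety $A \subset \C^N$ inherits a symplectic form,
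which does not depend on the embedding up to symplectomorphism \cite{EG}.
McLean \cite{McL} asked how far this form determines the log Kodaira dimension
$\lk(A) \in \{-\infty,0,\dots,\dim_\C A\}$.
He proved that it does so for acyclic surfaces.
He also proved that a threefold with $\lk = 2$, compactified by a nef normal crossing divisor
linearly equivalent to a smooth one, is not symplectomorphic to a variety of log general type.
His method was to show that a symplectic uniruledness property implies that $A$ is
{\it algebraically $k$-uniruled}, that is, covered by images of $\P^1$ with at most $k$ points removed.
The opposite implication was checked for particular fibrations.

Since then, sufficient conditions for symplectic uniruledness have been found in Floer theory
and symplectic field theory (\cite{Li}, \cite{MZ}),
and exact embeddings between divisor complements in projective space have been studied in \cite{GS}.
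Li and Ning \cite{LN} treat symplectic log Kodaira dimension $-\infty$ for four dimensional pairs,
where the compactifying divisor is part of the data.
As far as we know, the results of \cite{McL} have remained the most general ones on the original question.

Write $B \preceq A$ if $A$ and $B$ are smooth affine varieties of the same dimension $n$
and a Liouville domain associated to $B$ embeds exactly in $A$.
If $A$ and $B$ are symplectomorphic then $B \preceq A$ and $A \preceq B$.
We prove that $B \preceq A$ has the following consequences.
\begin{enumerate}
\item If $A$ is algebraically $k$-uniruled then so is $B$ (Theorem \ref{theorem:monotone}).
\item If $\lk(A) = -\infty$ then $\lk(B) = -\infty$ (Theorem \ref{theorem:main}).
\item If $\lk(A) < n$ then $\lk(B) < n$ (Theorem \ref{theorem:main}).
\item If $n = 2$ then $\lk(B) \leq \lk(A)$ (Theorem \ref{theorem:surfaces}).
\end{enumerate}
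Thus log Kodaira dimension is a symplectic invariant of all smooth affine surfaces,
and its two extreme values are symplectic invariants in all dimensions.
For $n \geq 3$ we do not distinguish the values $0,\dots,n-1$ from one another.
Statement (3) uses the theorem in Xu's preprint \cite{Xu} that a klt Fano variety has a free rational curve
in its smooth locus. This is needed only when $0 \leq \lk(A) \leq n-3$.
All other results rest on published work alone.

The proof of (1) is a logarithmic version of the argument of Koll\'ar and Ruan.
We record tangency to the divisor at infinity by an orbifold structure,
as in \cite{Ca}, \cite{ACW} and \cite{TY}.
Because this divisor supports an ample one, a degenerating curve cannot gain punctures,
and so a minimal curve through a very general point gives a nonzero Gromov--Witten invariant.
It follows that the three notions of uniruledness in \cite{McL} coincide.
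To obtain (2) and (3) we show that $\lk = -\infty$ is equivalent to $1$-uniruledness
and that $\lk < n$ is equivalent to $2$-uniruledness.
The first equivalence can also be deduced from the recent logarithmic bend-and-break theorem of
Chen and Tseng \cite{CT1}; we give a short proof for affine varieties.
For (4) it remains to separate $\lk = 0$ from $\lk = 1$, which uniruledness cannot do.
Here we use curves of large genus which have area of order $m$ and pass through roughly $m^2$ points.

Section \ref{section:liouville} turns pseudoholomorphic curves in $A$ into algebraic curves in $B$.
Section \ref{section:GW} recalls what we need about orbifold Gromov--Witten invariants,
and Section \ref{section:uniruled} uses them to prove (1).
The results on log Kodaira dimension are in Section \ref{section:logkodaira}.
The appendix contains a deformation lemma for curves through very general points.

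\section{Liouville domains and algebraic curves} \label{section:liouville}

We write $U^o$ for the interior of a set $U$, and $d^c f = df \circ J$.
Let $A \subset \C^N$ be a smooth affine variety of dimension $n \geq 1$ and let $\theta_A$ be the restriction of
$\frac12 \sum_i (x_i dy_i - y_i dx_i)$.
Then $(A,\theta_A)$ is the completion of the Liouville domain $\overline{A}$ cut out by a large ball.

Fix a smooth projective compactification $X$ of $A$ such that $D = X \setminus A = \sum_j D_j$
has simple normal crossings and supports a very ample divisor $H = \sum_j a_j D_j$ with all $a_j > 0$.
Let $J_X$ be the complex structure of $X$ and let $s$ be a section with divisor $H$.
Choose a positively curved metric on $\mathcal O(H)$, let $\phi_X$ be a positive multiple of $-\log\|s\|$,
and put $\theta_X = -d^c\phi_X$.
We choose the multiple so that $d\theta_X$ extends to a K\"ahler form $\omega_X$ in the class $c_1(H)$.
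Put $A_c = \{\phi_X \leq c\}$.
For a second variety $B$ the same data are written $Y, E, H_Y, \phi_Y, \theta_Y, \omega_Y, B_c$.

We use the following standard facts.
\begin{enumerate}[(L1)]
\item For large $c$, $(A_c,\theta_X)$ is a Liouville domain deformation equivalent to $\overline{A}$
\cite[Lemma 8.2]{McL}.
\item The whole of $(A,\theta_X)$ embeds exactly in a Liouville domain deformation equivalent to $\overline{A}$
\cite[Lemma 3.6]{McL}.
\item Deformation equivalent Liouville domains have exact symplectomorphic completions,
and symplectomorphic completions are exact symplectomorphic \cite[Chapter 11]{CE}.
\end{enumerate}

\begin{defn}
We write $B \preceq A$ if $\dim B = \dim A$ and there is an embedding $j : \overline{B} \to A$
such that $j^*\theta_A - \theta_B$ is exact.
\end{defn}

By (L3), this holds whenever $A$ and $B$ are symplectomorphic.
If $B \preceq A$ then there are a number $\lambda > 0$ and an open embedding $\iota : B \to A$ such that
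\begin{equation} \label{eqn:iota}
\lambda\, \iota^*\theta_X - \theta_Y \quad \text{is exact.}
\end{equation}
Indeed, (L2) and (L3) embed $(B,\theta_Y)$ exactly in a compact part of $(B,\theta_B)$.
The backward Liouville flow moves this into $\overline{B}$, and $j$ moves it into $(A,\theta_A)$.
By (L1) and (L3) the latter is the completion of $A_c$, and a second backward flow moves the image into $A_c$.
Each step preserves the Liouville form up to an exact form and a positive constant.
We fix $\iota$ and $\lambda$ whenever $B \preceq A$.

An $\omega_X$-compatible almost complex structure $J$ on $X$ is {\it admissible} if $J = J_X$ near $D$.
It is {\it $c$-admissible} if, in addition, $\iota$ is $J$-holomorphic on a neighbourhood of $B_c$.
Such $J$ exist for every $c$, because $\iota(B_c)$ is a compact subset of $A$.
For admissible $J$, a {\it $J$-curve} is a $J$-holomorphic map $u : S \to X$ from a compact Riemann surface,
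possibly disconnected, such that no component is constant or maps into $D$.
Its {\it degree} is $H \cdot u = \int_S u^*\omega_X$.
The set $u^{-1}(D)$ is finite and its points are the {\it ends} of $u$.
Every component has positive degree and so has at least one end.
We write $S^\times = S \setminus u^{-1}(D)$. A $J_X$-curve is called {\it algebraic}.

If $\Sigma$ is a punctured Riemann surface whose components have genus $g_i$ and $k_i \geq 1$ punctures, we put
\[ h(\Sigma) = \sum_i (g_i + k_i - 1). \]
This is the largest dimension of a subspace of $H_1(\Sigma;\Q)$ on which the intersection form vanishes.
Such a subspace is spanned by disjoint embedded circles.

The next theorem extends \cite[Theorem 3.3]{McL} to higher genus and several points.
We use Bishop's theorems in place of degeneration to the normal cone.

\begin{theorem} \label{theorem:algebraize}
Suppose $B \preceq A$. Fix $p_1,\dots,p_N \in B$ and numbers $\Lambda, h_0$.
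Suppose that for every $c$ there are a $c$-admissible $J$ and a $J$-curve $u : S \to X$ of degree at most $\Lambda$
through $\iota(p_1),\dots,\iota(p_N)$ with $h(S^\times) \leq h_0$.
Then there is a reduced algebraic curve $\Gamma \subset B$ through $p_1,\dots,p_N$
whose closure $\overline\Gamma \subset Y$ and normalization $\widetilde\Gamma$ satisfy
\[ H_Y \cdot \overline\Gamma \leq \lambda\Lambda, \qquad h(\widetilde\Gamma) \leq h_0. \]
If all components of all the surfaces $S$ have genus zero, then so do all components of $\widetilde\Gamma$.
\end{theorem}

We first need a form of \cite[Lemma 2.3]{McL}, whose proof is the maximum principle of \cite[Lemma 7.2]{AS}.

\begin{lemma} \label{lemma:injective}
Let $J$ be $c$-admissible, let $u : S \to X$ be a $J$-curve, and let $c' < c$ be a regular value of
$\psi = \phi_Y \circ \iota^{-1} \circ u$.
Put $S' = u^{-1}(\iota(B_{c'}))$. Then $H_1(S';\Q) \to H_1(S^\times;\Q)$ is injective.
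\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:injective}]
By excision, $H_2(S^\times,S';\Q)$ is spanned by the compact components of the closure of $S^\times \setminus S'$.
Suppose $T$ is such a component.
By (\ref{eqn:iota}) there is a primitive $\theta$ of $\lambda\omega_X$ on $A$ with $\iota^*\theta = \theta_Y$ on $B_c$.
If $v$ points out of $T$ along $\partial T$ then $d\psi(v) < 0$, the vector $iv$ orients $\partial T$,
and $u^*\theta(iv) = d\psi(v)$. Hence
\[ 0 < \lambda \int_T u^*\omega_X = \int_{\partial T} u^*\theta \leq 0, \]
which is absurd. So $H_2(S^\times,S';\Q) = 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:algebraize}]
Take $c_\nu \to \infty$ and corresponding curves $u_\nu : S_\nu \to X$.
By the proper mapping theorem, $\Gamma_\nu = \iota^{-1}(u_\nu(S_\nu)) \cap B_{c_\nu}^o$
is an analytic subset of $B_{c_\nu}^o$ of pure dimension one. Its $\omega_Y$-area is at most $\lambda\Lambda$.
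By Bishop's compactness theorem (\cite{Bi}, \cite[\S 15.5]{Ch}), a subsequence converges,
locally in the Hausdorff sense, to an analytic subset $\Gamma \subset B$ of pure dimension one
and area at most $\lambda\Lambda$. It contains the points $p_a$.
Since its area is finite, its closure in $Y$ is analytic (\cite{Bi}, \cite[\S 18.3]{Ch}), hence algebraic.
The area equals $H_Y \cdot \overline\Gamma$.

It remains to control the topology.
Choose a regular function $f$ on $B$ which vanishes at the singular points of $\Gamma$ but on no component of $\Gamma$.
Let $F \subset \Gamma$ be obtained from $\widetilde\Gamma$ by removing small closed discs
around the punctures and around the zeros of $f$.
Choose disjoint circles $\sigma_1,\dots,\sigma_{h(\widetilde\Gamma)} \subset F$
which are independent in $H_1(\widetilde\Gamma;\Q)$.
They are independent in $H_1(\Gamma;\Q)$ too, since $\Gamma$ is obtained from $\widetilde\Gamma$
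by identifying finitely many points.
Let $O$ be an open neighbourhood of $\Gamma$ which retracts onto $\Gamma$.

The curve $\Gamma \setminus f^{-1}(0)$ is a closed submanifold of the Stein manifold $B \setminus f^{-1}(0)$,
and its normal bundle is holomorphically trivial.
By \cite{DG}, $F$ therefore has a neighbourhood $V \cong F \times \mathbb B$, with $\mathbb B \subset \C^{n-1}$ a ball,
such that $\overline V \cong \overline F \times \overline{\mathbb B}$ is a compact subset of $O$
meeting $\Gamma$ only in $\overline F \times \{0\}$.
For large $\nu$, the set $\Gamma_\nu$ meets each component of $V$ and misses $\overline F \times \partial\mathbb B$.
So the projection
\[ \pi_\nu : u_\nu^{-1}(\iota(V)) \longrightarrow F \]
is proper and holomorphic, and its image meets every component of $F$.
Its domain has no compact component, so it is a finite branched covering.
A branched cover of a surface of positive genus has positive genus. This proves the last assertion of the theorem.

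Move the $\sigma_i$ slightly off the branch values and choose a component $\widetilde\sigma_i$ of each $\pi_\nu^{-1}(\sigma_i)$.
These are disjoint circles in $S_\nu^\times$.
Choose $c'$ with $\overline V \subset B_{c'}^o$ which is a regular value in Lemma \ref{lemma:injective} for all $\nu$.
For large $\nu$ we have $c_\nu > c'$ and $\Gamma_\nu \cap B_{c'} \subset O$.
By that lemma, a linear relation among the $\widetilde\sigma_i$ in $H_1(S_\nu^\times;\Q)$
already holds in $u_\nu^{-1}(\iota(B_{c'}))$. It therefore holds in $O$, and so in $\Gamma$.
There $\widetilde\sigma_i$ becomes a nonzero multiple of $\sigma_i$, so the relation is trivial.
Hence $h(\widetilde\Gamma) \leq h(S_\nu^\times) \leq h_0$.
\end{proof}

\section{Orbifold Gromov--Witten invariants} \label{section:GW}

Fix an integer $r \geq 2$. Let $\cX$ be the orbifold obtained from $X$ by taking an $r$th root of each $D_j$ \cite{Ca}.
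At a point where $D = \{z_1 \cdots z_m = 0\}$ it has a chart with group $\mu_r^m$ and coordinates $w_j$,
where $z_j = w_j^r$ for $j \leq m$ and $z_j = w_j$ for $j > m$.
It carries a line bundle $\cL$ with a section whose $r$th power is $(\mathcal O(H),s)$.

An admissible $J$ lifts to $\cX$, and there is a symplectic form on $\cX$ compatible with both $J$ and $J_X$.
To see this, let $s_j$ be a section with divisor $D_j$, and let $\chi$ be a cutoff function
which is $1$ near $D$ and is supported where $J = J_X$. Put
\[ \widetilde\omega = \omega_X - \eta\, dd^c \Big( \chi \sum_j \|s_j\|^{2/r} \Big). \]
In the chart above, $\omega_X$ is semipositive, and its kernel at the origin is spanned by
$\partial_{w_1},\dots,\partial_{w_m}$. The second term is smooth and is positive on this kernel.
By compactness, $\widetilde\omega$ has the required properties for small $\eta > 0$.

We use the genus zero invariants of Chen and Ruan \cite[Sections 2.3 and 3.4]{CR}.
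A stable map $\widetilde u : \cS \to \cX$ is a representable $J$-holomorphic map from a connected nodal orbifold curve
of genus zero, with orbifold points only at markings and nodes, and with inverse monodromies on the two branches of a node.
The underlying map $u : S \to X$ is an ordinary stable map.
Each marking is assigned a sector of $\cX$. A sector consists of a vector $(\gamma_j)$ with entries in $\Z/r$
and a component of $\bigcap_{\gamma_j \neq 0} D_j$. It is {\it twisted} if some $\gamma_j \neq 0$.
At a point $y$ of a component which does not map into $D$, the monodromy is the vector of contact orders
$\mathrm{ord}_y\, u^*D_j$ modulo $r$.
Conversely, a $J$-curve $\P^1 \to X$ with its ends marked has a unique lift, with sectors given by this rule.

Fix $\beta \in H_2(X;\Z)$ and twisted sectors $\gamma^1,\dots,\gamma^k$ for markings $x_1,\dots,x_k$.
Let $x_0,y_1,\dots,y_e$ be untwisted markings. The invariant
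\begin{equation} \label{eqn:GW}
\big\langle [\mathrm{pt}], 1_{\gamma^1},\dots,1_{\gamma^k}, H^2,\dots,H^2 \big\rangle^{\cX}_{0,\beta} \in \Q
\end{equation}
does not depend on the compatible almost complex structure used to define it.
Like any virtual count, it has the following two properties.
\begin{enumerate}[(G1)]
\item If it is nonzero, then for every compatible $J$ and every $p \in A$ there is a stable map
with this class and these sectors which sends $x_0$ to $p$.
\item Take $J = J_X$, a point $p \in A$, and complex suborbifolds $Z_1,\dots,Z_e$ representing $H^2$.
Suppose that the set of stable maps with $x_0 \mapsto p$ and $y_a \mapsto Z_a$ is finite and nonempty.
Suppose that each of them has smooth domain and is unobstructed, and that the evaluation map is transverse to
$\{p\} \times \prod_a Z_a$ there. Then the invariant is positive.
\end{enumerate}

If $R$ is a component of a tree of rational curves $S$ and $y \in R$, the {\it branch at $y$} is the following set $T_y$.
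It is $\{y\}$ if $y$ is not a node, and otherwise it is the connected component of $\overline{S \setminus R}$ containing $y$.
Branches at different points of $R$ are disjoint.

\begin{lemma} \label{lemma:ends}
Let $J$ be admissible and suppose $r > H \cdot \beta$.
Let $\widetilde u$ be a stable map of class $\beta$, and let $R$ be a nonconstant component which does not map into $D$.
Then the branch at every end of $u|_R$ contains a twisted marking.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:ends}]
Let $y$ be an end and put $m = \mathrm{ord}_y (u|_R)^*s$.
By positivity of intersections, $0 < m \leq H \cdot u|_R$.
The age of $\widetilde u^*\cL$ at $y \in R$ is $m/r$ modulo $\Z$.
Suppose that $T_y$ has no twisted marking.
If $T_y = \{y\}$ then $y$ is not an orbifold point, so $r$ divides $m$. This is impossible because $0 < m < r$.

Otherwise recall that the degree of an orbifold line bundle is congruent modulo $\Z$ to the sum of its ages.
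The ages cancel in pairs at the nodes inside $T_y$, and the age at $y \in T_y$ is $-m/r$.
The degree of $\widetilde u^*\cL$ on $T_y$ is $(H \cdot u|_{T_y})/r$. So $r$ divides $H \cdot u|_{T_y} + m$.
But every component has nonnegative degree, and so
\[ 0 < H \cdot u|_{T_y} + m \leq H \cdot \beta < r. \qedhere \]
\end{proof}

\section{Uniruled smooth affine varieties} \label{section:uniruled}

A {\it $k$-curve} is a $J$-curve with domain $\P^1$ and at most $k$ ends.
Following \cite{McL}, we call $A$ {\it algebraically $k$-uniruled} if every point of $A$ lies on an algebraic $k$-curve.

\begin{theorem} \label{theorem:criterion}
The following are equivalent.
\begin{enumerate}
\item $A$ is algebraically $k$-uniruled.
\item The algebraic $k$-curves do not all lie in a countable union of proper subvarieties of $X$.
\item There is $d$ such that, for every admissible $J$, every point of $A$ lies on a $J$-holomorphic $k$-curve
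of degree at most $d$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{theorem:criterion}]
Clearly (3) implies (1) and (1) implies (2). Assume (2).
Choose a point $p$ which lies on an algebraic $k$-curve and is very general in the sense of Lemma \ref{lemma:general}.
Among algebraic curves $\P^1 \to X$ through $p$, consider those with the least number $k_0 \leq k$ of ends,
and among these choose $u_0$ of least degree $d$.
Let $\beta$ be its class and put $r = d+1$.
Its contact orders are at most $d$, so its ends determine twisted sectors $\gamma^1,\dots,\gamma^{k_0}$.
Let $\cM$ be the space of $J_X$-holomorphic stable maps to $\cX$ with this class and these sectors,
with markings $x_0,\dots,x_{k_0}$, and with $x_0 \mapsto p$. It is compact and nonempty.
We will show in three steps that an invariant (\ref{eqn:GW}) is positive.

{\it Step 1: every element of $\cM$ has smooth domain.}
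The domain is connected, so some nonconstant component $R$ passes through $p$.
By Lemma \ref{lemma:ends} it has at most $k_0$ ends, and its degree is at most $d$.
The normalization of its image also passes through $p$ and has no more ends than $R$.
By the choice of $u_0$, it follows that $R$ has exactly $k_0$ ends, has degree $d$, and is birational onto its image.
All other components are therefore constant.
The branch at each end contains exactly one twisted marking. It maps to $D$, so it does not contain $x_0$.
Any other branch contains no marking except possibly $x_0$.
A tree of constant components with at most one marking is unstable, so the domain is $R$.
In particular the ends are exactly $x_1,\dots,x_{k_0}$.

{\it Step 2: $\cM$ is regular.}
Let $\widetilde u \in \cM$ and let $\rho : \cS \to \P^1$ be the map to the underlying curve. We claim that
\[ \rho_*\widetilde u^*T_{\cX} = u^*T_X(-\log D). \]
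Near $x_i$ choose a uniformizing coordinate $\zeta$, with group $\mu_q$.
If the contact order with $D_j$ is $b > 0$, then $w_j \circ \widetilde u$ is a unit times $\zeta^{qb/r}$, and $qb/r < q$.
So the invariant multiples of $\partial_{w_j}$ are generated by $w_j\partial_{w_j} = r z_j\partial_{z_j}$.
This proves the claim.
Likewise, the vector fields on $\cS$ which vanish at the markings push forward to $T_{\P^1}(-x_0-\dots-x_{k_0})$.
Since $\rho_*$ is exact, the deformation and obstruction spaces of $\widetilde u$ are $H^0(\cN)$ and $H^1(\cN)$, where
\[ \cN = \mathrm{coker}\big( T_{\P^1}(-x_0-\dots-x_{k_0}) \to u^*T_X(-\log D) \big). \]
By Lemma \ref{lemma:general}, $H^0(\cN) \to T_pX$ is onto.
So $\cN$ modulo torsion is a sum of line bundles of nonnegative degree, and $H^1(\cN) = 0$.
Thus $\widetilde u$ is unobstructed and evaluation at $x_0$ is a submersion there.
By Step 1, $\widetilde u$ has no automorphisms.
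So $\cM$ is a compact complex manifold of the expected dimension, which we call $e$.

{\it Step 3: cutting down.}
Let $\cC \to \cM$ be the family of underlying curves.
Embed $X$ by $H$ and let $Z_1,\dots,Z_e$ be general linear sections of codimension two. They miss $p$.
Let $W \subset \cM$ be an irreducible compact analytic set of dimension $l \geq 1$.
Only finitely many elements of $\cM$ have a given image, by Step 1.
So the curves in $W$ sweep out a projective variety of dimension at least two, and this meets $Z_a$.
The preimage of $Z_a$ in $\cC|_W$ has dimension at least $l-1$, and it contains no fibre because $p \notin Z_a$.
So the curves in $W$ which meet $Z_a$ form a nonempty compact analytic set of dimension at least $l-1$.
By induction, some curve in $\cM$ meets every $Z_a$.

Let $\cC^e$ be the $e$-fold fibre product of $\cC$ over $\cM$. It is a compact manifold of dimension $2e$.
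By Sard's theorem, the evaluation map $\cC^e \to X^e$ is transverse to $\prod_a Z_a$,
and the preimage of $\prod_a Z_a$ misses the divisor on which some $y_a$ equals another marking.
This preimage is finite, and we have just seen that it is nonempty.
A stable map with $x_0 \mapsto p$ and $y_a \mapsto Z_a$ determines a point of this preimage,
by forgetting the $y_a$ and stabilizing. The markings at that point are distinct, so no component was contracted.
Adding the markings $y_a$ changes $\cN$ only by torsion, so these maps are unobstructed.
By (G2), the invariant (\ref{eqn:GW}) is positive.

Now let $J$ be admissible and let $p' \in A$.
The computation above applies for any choice of $\widetilde\omega$, so (G1) gives a $J$-holomorphic stable map
with $x_0 \mapsto p'$. Some nonconstant component of it passes through $p'$.
This has degree at most $d$, and it has at most $k_0$ ends by Lemma \ref{lemma:ends}.
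\end{proof}

Condition (3) implies that $A$ is compactified $k$-uniruled in the sense of \cite[Section 5]{McL}.
Together with \cite[Theorems 3.3 and 5.3]{McL}, this shows that the three notions of $k$-uniruledness in that paper
are equivalent. We will need only the following consequence, which we prove directly.

\begin{theorem} \label{theorem:monotone}
If $B \preceq A$ and $A$ is algebraically $k$-uniruled, then $B$ is algebraically $k$-uniruled.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{theorem:monotone}]
Let $p \in B$. By Theorem \ref{theorem:criterion}, for every $c$-admissible $J$ there is a $k$-curve through $\iota(p)$
of degree at most $d$, where $d$ is independent of $c$.
Apply Theorem \ref{theorem:algebraize} with $N = 1$ and $h_0 = k-1$.
A component of the resulting curve through $p$ has genus zero and at most $k$ punctures.
\end{proof}

\section{Log Kodaira dimension and uniruledness} \label{section:logkodaira}

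The log Kodaira dimension $\lk(A)$ is the Iitaka dimension of $K_X + D$.
It does not depend on the compactification, and $A$ is of {\it log general type} if $\lk(A) = n$.

Fix a rational $\epsilon > 0$ so small that all coefficients of $\Delta = D - \epsilon H$ are positive.
Then $(X,\Delta)$ is klt and $\Delta$ is big.
Replacing $\epsilon H$ by a general $\Q$-linearly equivalent divisor, we get
\begin{equation} \label{eqn:klt}
K_X + D \sim_\Q K_X + \Theta, \qquad (X,\Theta) \text{ klt}, \quad \Theta \text{ big}.
\end{equation}
So \cite{BCHM} applies: if $K_X + D$ is pseudoeffective, then $(X,\Theta)$ has a minimal model
with semiample log canonical class, and in particular $\lk(A) \geq 0$.
This observation is due to Gongyo \cite[Proposition 4.1]{Fu}.

\subsection{Arbitrary dimension}

\begin{theorem} \label{theorem:main}
Let $B \preceq A$ be smooth affine varieties of dimension $n$.
If $\lk(A) = -\infty$ then $\lk(B) = -\infty$. If $\lk(A) < n$ then $\lk(B) < n$.
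In particular, both conditions are invariant under symplectomorphism.
\end{theorem}

This will follow from Theorem \ref{theorem:monotone} and a purely algebraic statement.

\begin{theorem} \label{theorem:algebraic}
A smooth affine variety $A$ of dimension $n$ is algebraically $1$-uniruled if and only if $\lk(A) = -\infty$.
It is algebraically $2$-uniruled if and only if $\lk(A) < n$.
\end{theorem}

We need five lemmas. All curves in this subsection are algebraic, and the first two lemmas hold in any characteristic.
The first is where we use that $A$ is affine; compare Jelonek's work on nonproper polynomial maps \cite{Je}.

\begin{lemma} \label{lemma:bubble}
Let $v : \Sigma \dashrightarrow X$ be a rational map from a smooth surface, and let $o \in \Sigma$.
Let $G_1,\dots,G_k$ be curves through $o$ which are smooth at $o$.
Suppose that, near $o$, the map $v$ is a morphism to $A$ off $\bigcup_i G_i$.
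Let $v' : \Sigma' \to X$ be a resolution of $v$ by point blowups, and let $R$ be an exceptional curve over $o$
whose image is a curve meeting $A$. Then $v'|_R$ is a $k$-curve.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:bubble}]
The preimage $P$ of $o$ is a tree of smooth rational curves with negative definite intersection form.
The proper transform of $G_i$ meets $P$ in a single point $y_i$.
Near $P$, the effective divisor $v'^*H$ is supported on $P$ and these proper transforms, and it does not contain $R$.
Let $y$ be an end of $R$. It suffices to show that the branch $T_y \subset P$ contains some $y_i$.

Suppose it does not. Some component of $v'^*H$ passes through $y$,
so the part $W$ of $v'^*H$ supported on $T_y$ is nonzero.
No other component of $v'^*H$ meets $T_y$. Hence $v'^*H \cdot W = W^2 < 0$, although $v'^*H$ is nef.
\end{proof}

\begin{lemma} \label{lemma:rigidity}
Let $C$ be a smooth projective curve, let $Q \subset C$ be finite, and let $c_1,\dots,c_b \in C \setminus Q$
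be distinct, with $b \geq 1$.
Let $f_t : C \to X$ be a nonconstant family of maps over an irreducible curve.
Suppose that $f_t(C \setminus Q) \subset A$ and that $p_i = f_t(c_i)$ is independent of $t$.
Then some $p_i$ lies on a $1$-curve of degree at most $(H \cdot f_t)/b$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:rigidity}]
Let $T$ be the smooth projective model of the parameter curve, so that the family is a rational map
$v : C \times T \dashrightarrow X$.
If all regular functions on $A$ pulled back to regular functions on $(C \setminus Q) \times T$, the family would be constant.
So one of them has a pole along some $C \times \{t_0\}$, and $v$ maps this curve into $D$.

Resolve $v$. The preimage of $(c_i,t_0)$ is connected.
It meets the proper transform of $\{c_i\} \times T$, which maps to $p_i$,
and that of $C \times \{t_0\}$, which maps into $D$.
So it has a nonconstant component $R_i$ through $p_i$.
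By Lemma \ref{lemma:bubble} with $G_1 = C \times \{t_0\}$, each $R_i$ is a $1$-curve.
The $R_i$ are distinct components of the fibre over $t_0$, so their degrees add up to at most $H \cdot f_t$.
\end{proof}

The next proof is the argument of Miyaoka and Mori \cite{MM},
with the contact divisor held fixed as in \cite[Section 5]{KM}.
The lemma is also a consequence of \cite[Theorem 1.1]{CT1}, which does not assume that $A$ is affine.

\begin{lemma} \label{lemma:bendbreak}
If $K_X + D$ is not pseudoeffective then $A$ is algebraically $1$-uniruled.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:bendbreak}]
By \cite[Theorem 0.2]{BDPP} there is a family of irreducible curves covering $X$
on which $K_X + D$ has degree $-\alpha < 0$. Let $\delta$ be their $H$-degree and fix an integer $d_0 > n\delta/\alpha$.
The union of the $1$-curves of degree at most $d_0$ is constructible.
By Theorem \ref{theorem:criterion} it suffices to show that it is dense.
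Suppose that it lies in a proper closed subset $Z$, which we may assume contains $D$.
Let $f : C \to X$ be the normalization of a member of the family not contained in $Z$, and let $g$ be the genus of $C$.

Spread out these data over a finitely generated subring of $\C$, localized so that all our hypotheses hold in every fibre.
Pass to a geometric fibre over a closed point.
Let $f_q$ be the composite of $f$ with a Frobenius morphism of large degree $q$. Its domain $C_q$ has genus $g$.
Put $b = \lfloor q\alpha/n \rfloor - g$ and choose distinct $c_1,\dots,c_b \in C_q$ with $f_q(c_i) \notin Z$.

The scheme $\mathrm{Hom}(C_q,X)$ has dimension at least $-K_X \cdot f_q + n(1-g)$ at $f_q$ \cite[II.1.2]{Ko1}.
The conditions $f'(c_i) = f_q(c_i)$ are given locally by $nb$ equations,
and the conditions $f'^*D_j \geq f_q^*D_j$ by $D \cdot f_q$ equations in all.
The locus they define therefore has dimension at least
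\[ q\alpha + n(1-g) - nb \geq n > 0 \]
at $f_q$. Near $f_q$ on this locus we have $f'^*D_j = f_q^*D_j$, since the degrees agree.
Lemma \ref{lemma:rigidity} gives a $1$-curve through a point outside $Z$, of degree at most $q\delta/b$.
For large $q$ this is at most $d_0$.

The maps $w : \P^1 \to X$ of degree $m \in \{1,\dots,d_0\}$ such that $w(0) \notin Z$
and $w^*s$ vanishes to order $m$ at $\infty$ form a scheme of finite type over our ring.
Its fibres over all closed points are nonempty, so its generic fibre is nonempty.
It therefore has a complex point, contrary to the choice of $Z$.
\end{proof}

\begin{lemma} \label{lemma:collide}
Let $f : \P^1 \to X$ be nonconstant with $f(0) = p \in A$ and $(K_X + D) \cdot f \leq 0$.
Then $p$ lies on a $2$-curve.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:collide}]
Put $m_j = D_j \cdot f$ and $m = \sum_j m_j \geq 1$.
The space of maps $\P^1 \to X$ with $0 \mapsto p$ has an irreducible component $\mathcal H$ through $f$
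of dimension at least $-K_X \cdot f \geq m$ \cite[II.1.7]{Ko1}. Consider the morphism
\[ \mathcal H \longrightarrow \prod_j \mathrm{Sym}^{m_j}(\P^1 \setminus \{0\}), \qquad f' \mapsto (f'^*D_j)_j. \]
Its target has dimension $m$.
If it is not dominant then it has a fibre of positive dimension,
and Lemma \ref{lemma:rigidity} with $b = 1$ gives a $1$-curve through $p$.

If it is dominant then its image contains a dense open set.
So there is a family $f_t$ in $\mathcal H$, over an open subset of a smooth projective curve $T$,
whose ends are $x_1(t),x_2,\dots,x_m$, where $x_2,\dots,x_m \neq 0$ are fixed and $x_1 : T \to \P^1$ is nonconstant.
Choose $t_0 \in T$ with $x_1(t_0) = 0$, and resolve the rational map $\P^1 \times T \dashrightarrow X$.
The preimage of $o = (0,t_0)$ meets the proper transform of $\{0\} \times T$, which maps to $p$,
and that of the graph of $x_1$, which maps into $D$.
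So it has a nonconstant component through $p$.
This is a $2$-curve by Lemma \ref{lemma:bubble}, applied to $\P^1 \times \{t_0\}$ and the graph of $x_1$.
\end{proof}

Recall that a nonconstant map from $\P^1$ to a smooth variety is {\it free}
if it pulls back the tangent bundle to a globally generated bundle. We quote the following result.

\begin{theorem}[{Xu \cite[Theorem 1.1]{Xu}}] \label{theorem:xu}
The smooth locus of a klt Fano variety of positive dimension contains a free rational curve.
\end{theorem}

In dimension two this is due to Keel and McKernan \cite{KM}. See also \cite{CT2}.

\begin{lemma} \label{lemma:mmp}
If $\lk(A) < n$, then a general point of $A$ lies on a rational curve $f : \P^1 \to X$ with $(K_X + D) \cdot f \leq 0$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:mmp}]
The divisor $K_X + D = K_X + \Delta + \epsilon H$ is not big, so $K_X + \Delta$ is not pseudoeffective.
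By \cite[Corollary 1.4.2]{BCHM}, the $(K_X + \Delta)$-minimal model program with scaling of $H$
ends with a birational contraction $\psi : X \dashrightarrow X'$ and a Mori fibre space $X' \to T$.
We use primes for pushforwards to $X'$.
For the last value $t > 0$ of the scaling parameter, $K_{X'} + \Delta' + tH'$ is nef and is numerically trivial over $T$,
and $\psi$ is $(K_X + \Delta + tH)$-nonpositive.
In particular $K_X + \Delta + tH$ is pseudoeffective. Since $K_X + D$ is not big, $t \geq \epsilon$.
A curve $\xi$ in a fibre has $(K_{X'} + \Delta') \cdot \xi < 0$ and hence $H' \cdot \xi > 0$. Therefore
\begin{equation} \label{eqn:nonpositive}
(K_{X'} + D') \cdot \xi = (\epsilon - t)\, H' \cdot \xi \leq 0.
\end{equation}

The variety $X'$ is $\Q$-factorial and klt, $\Delta'$ is effective, and the relative Picard number is one.
So a general fibre $F$ is a klt Fano variety.
By Theorem \ref{theorem:xu} its smooth locus contains a free rational curve.
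Along that locus $X'$ is smooth and the normal bundle of $F$ is trivial, so the curve is free in the smooth locus of $X'$.
The map $\psi^{-1}$ is an open immersion outside a closed set of codimension at least two.
General deformations of a free curve avoid such a set and cover a dense open set \cite[II.3]{Ko1}.
They lift to $X$, where their degree against $K_X + D$ is given by (\ref{eqn:nonpositive}).
\end{proof}

If $\lk(A) \geq 0$ in this proof, then (\ref{eqn:nonpositive}) and Iitaka's easy addition theorem give $\lk(A) \leq \dim T$.
So $\dim F \leq n - \lk(A)$, and \cite{KM} can replace \cite{Xu} when $\lk(A) \geq n-2$.

\begin{proof}[Proof of Theorem \ref{theorem:algebraic}]
That $1$-uniruledness implies $\lk(A) = -\infty$, and that $2$-uniruledness implies $\lk(A) < n$, is \cite[Lemma 6.1]{McL}.
If $\lk(A) = -\infty$ then $K_X + D$ is not pseudoeffective, by the discussion following (\ref{eqn:klt}),
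and Lemma \ref{lemma:bendbreak} applies.
If $0 \leq \lk(A) < n$ then a general point of $A$ lies on a $2$-curve by Lemmas \ref{lemma:mmp} and \ref{lemma:collide},
and Theorem \ref{theorem:criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
Apply Theorem \ref{theorem:algebraic} to $A$, then Theorem \ref{theorem:monotone} with $k = 1$ or $2$,
and then Theorem \ref{theorem:algebraic} to $B$.
\end{proof}

\begin{corollary} \label{corollary:tori}
A smooth affine variety with $\lk = -\infty$ contains no exact Lagrangian torus.
\end{corollary}

\begin{proof}[Proof of Corollary \ref{corollary:tori}]
The variety $(\C^*)^n$ is exact symplectomorphic to $T^*T^n$ and has $\lk = 0$.
A Weinstein neighbourhood of an exact torus in $A$, enlarged by the Liouville flow, would give $(\C^*)^n \preceq A$.
\end{proof}

\subsection{Dimension 2}

\begin{theorem} \label{theorem:surfaces}
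If $B \preceq A$ are smooth affine surfaces then $\lk(B) \leq \lk(A)$.
In particular, symplectomorphic smooth affine surfaces have the same log Kodaira dimension.
\end{theorem}

Only the case $\lk(A) = 0$ requires a new argument.
We first construct curves in $A$ through many points, and then show that a surface with $\lk \geq 1$ has no such curves.

\begin{lemma} \label{lemma:nefbig}
If $A$ is a surface with $\lk(A) = 0$, then $X$ is rational and carries a nef and big divisor $M$ with
$M \cdot (K_X + D) = 0$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:nefbig}]
Let $\pi : X \to X'$ be a minimal model of the pair $(X,\Theta)$ in (\ref{eqn:klt}), and put $\Theta' = \pi_*\Theta$.
Then $K_{X'} + \Theta'$ is semiample of Iitaka dimension zero, so $K_{X'} + \Theta' \sim_\Q 0$.
Thus $K_X + D$ is $\Q$-linearly equivalent to a $\pi$-exceptional divisor,
and we take $M$ to be the pullback of an ample Cartier divisor.

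We have $K_X \cdot M = -D \cdot M < 0$, because $D$ supports an ample divisor. So all plurigenera of $X$ vanish.
Write the big divisor $\Theta'$ as $\Theta' \sim_\Q G + G'$ with $G$ ample and $G'$ effective.
For small rational $\eta > 0$ the boundary $\Theta'' = (1-\eta)\Theta' + \eta G'$ is klt,
and $-(K_{X'} + \Theta'') \sim_\Q \eta G$ is ample.
By Kawamata--Viehweg vanishing, $H^1(X',\mathcal O) = 0$.
Since $X'$ has rational singularities, $H^1(X,\mathcal O) = 0$. So $X$ is rational by Castelnuovo's criterion.
\end{proof}

A {\it $J$-divisor} is a finite sum, with positive integer coefficients, of irreducible closed $J$-holomorphic curves in $X$.
Taubes' theorem \cite[Theorem 1.3]{Ta} and the wall crossing formula \cite{LL} give the following statement.
\begin{enumerate}
\item[(T)] Let $X$ be a rational surface and let $0 \neq G \in H^2(X;\Z)$ satisfy
$[\omega_X] \cdot (K_X - G) < 0$ and $N = \frac12 G \cdot (G - K_X) \geq 0$.
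Then for every compatible $J$, any $N$ points of $X$ lie on a $J$-divisor of class $G$.
\end{enumerate}

\begin{lemma} \label{lemma:manypoints}
Let $B \preceq A$ be surfaces with $\lk(A) = 0$.
There are a constant $\Lambda_1 > 0$ and integers $N_m \geq m^2/4$, defined for all large $m$, with the following property.
For any $N_m$ points of $A$ and any $c$, there are a $c$-admissible $J$ and a $J$-curve $u : S \to X$ through these points with
\[ H \cdot u \leq \Lambda_1 m, \qquad h(S^\times) \leq N_m + \Lambda_1. \]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:manypoints}]
Take $M$ from Lemma \ref{lemma:nefbig} and put
\[ L = mM + H, \qquad G = L - D, \qquad N_m = \tfrac12\, G \cdot (G - K_X). \]
Then $L$ is ample and $N_m = \frac12 m^2 M^2 + O(m)$. For large $m$, (T) applies to $G$.

{\it Step 1: choice of $J$.}
Start with a $c$-admissible structure.
Choose disjoint closed neighbourhoods $U_1$ of $\iota(B_c)$ and $U_2$ of $D$, with $J = J_X$ on $U_2$.
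Perturb $J$ outside $U_1 \cup U_2$ so that every simple closed $J$-holomorphic curve, of any genus,
which is not contained in $U_1 \cup U_2$ has nonnegative index \cite[Chapter 2]{We}.

We claim that $L \cdot \Gamma \geq 0$ for every irreducible closed $J$-holomorphic curve $\Gamma$.
If $\Gamma \subset U_2$ then $\Gamma$ is algebraic and this is clear.
If $\Gamma^2 \geq 0$ it follows from $b^+(X) = 1$, since $\Gamma$ and $L$ both pair positively with $[\omega_X]$.
In the remaining case $\Gamma$ is connected, meets $D$ and leaves $U_2$, so it is not contained in $U_1 \cup U_2$.
If $g$ is its genus, the index and adjunction inequalities read
\[ -K_X \cdot \Gamma + g - 1 \geq 0, \qquad \Gamma^2 + K_X \cdot \Gamma \geq 2g - 2. \]
As $\Gamma^2 < 0$, they force $\Gamma$ to be an embedded sphere of square $-1$.
The class of such a sphere is represented by a $J_X$-divisor \cite[Lemma 3.1]{McD}, so $L \cdot \Gamma > 0$.

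{\it Step 2: a genus bound.}
By (T) there is a $J$-divisor of class $G$ through the given points.
Adding $D$ gives a $J$-divisor $W_\infty$ of class $L$.
Write $p_a(W) = 1 + \frac12 W \cdot (W + K_X)$, so that
\begin{equation} \label{eqn:pa}
p_a(W + W') = p_a(W) + p_a(W') + W \cdot W' - 1.
\end{equation}
We claim that $p_a(W) \leq p_a(L)$ for every $J$-divisor $W$ with $0 < W \leq W_\infty$.
This is the usual connectedness argument for nef and big divisors; compare \cite{LZ}.

Suppose $W \neq W_\infty$, and write the class of $W$ as $tL + v$ with $v \cdot L = 0$.
Step 1 gives $0 \leq t \leq 1$, and
\[ W \cdot (W_\infty - W) = t(1-t)L^2 - v^2. \]
The intersection form is negative definite on $L^\perp$, and neither $W$ nor $W_\infty - W$ is null-homologous.
So this number is positive.
Hence some component $\Gamma$ of $W_\infty - W$ has $W \cdot \Gamma \geq 1$.
Since $p_a(\Gamma) \geq 0$, (\ref{eqn:pa}) gives $p_a(W + \Gamma) \geq p_a(W)$.
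After finitely many such steps we reach $W_\infty$, and the claim follows.

{\it Step 3: the curve.}
Let $\Gamma_1,\dots,\Gamma_l$ be the distinct components of $W_\infty$ not contained in $D$,
and let $u : S \to X$ be the union of their normalizations.
It passes through the given points and has degree at most $H \cdot G = O(m)$.
The genus of $\Gamma_i$ is at most $p_a(\Gamma_i)$, it has at most $\Gamma_i \cdot D$ ends,
and $\Gamma_i \cdot \Gamma_j \geq 0$ for $i \neq j$. By (\ref{eqn:pa}) and Step 2,
\[ p_a(D) + h(S^\times) \leq p_a\Big(D + \sum_i \Gamma_i\Big) \leq p_a(G + D) = p_a(D) + N_m + G \cdot (K_X + D). \]
Finally, $G \cdot (K_X + D) = (H - D) \cdot (K_X + D)$ does not depend on $m$.
\end{proof}

\begin{lemma} \label{lemma:fewpoints}
Let $B$ be a smooth affine surface with $\lk(B) \geq 1$, and let $\Lambda_1 > 0$.
There is a constant $\Lambda_2$ with the following property.
For every $N$, every reduced algebraic curve $\Gamma \subset B$ through $N$ very general points
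with $h(\widetilde\Gamma) \leq N + \Lambda_1$ satisfies $N \leq \Lambda_2\, H_Y \cdot \overline\Gamma$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:fewpoints}]
Choose $\ell \geq 1$ with $\ell(K_Y + E) \sim F + F'$, where $F \neq 0$ moves without fixed components and $F'$ is effective.
Then $F$ is nef. Take the points outside $F'$ and very general in the sense of Lemma \ref{lemma:general}.
Assign each point to one component of $\overline\Gamma$ containing it, and discard the components which receive no point.
Let the remaining components $\Gamma_i$ have geometric genus $g_i$, with $k_i \geq 1$ ends and $N_i \geq 1$ points. Put
\[ h_i = g_i + k_i - 1, \qquad \alpha_i = (K_Y + E) \cdot \Gamma_i, \qquad \delta_i = H_Y \cdot \Gamma_i. \]
Since $\Gamma_i \not\subset F'$, we have $\ell\alpha_i \geq F \cdot \Gamma_i \geq 0$.

By Lemma \ref{lemma:general}, the normalization of $\Gamma_i$ carries a line bundle
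of degree at most $2g_i - 2 + k_i - \alpha_i$ with at least $N_i$ independent sections.
If this bundle is nonspecial, Riemann--Roch gives $N_i \leq h_i - \alpha_i$.
If it is special, then $N_i \leq g_i \leq h_i$, and Clifford's theorem gives
$N_i \leq g_i + \frac12(k_i - \alpha_i) \leq h_i - \frac12(\alpha_i - 1)$.
In both cases
\[ h_i - N_i \geq \max\big\{0, \tfrac12(\alpha_i - 1)\big\}. \]
The left hand sides add up to at most $\Lambda_1$.
So $\alpha_i \leq 2\Lambda_1 + 1$, and $F \cdot \Gamma_i \leq b$ where $b = \ell(2\Lambda_1 + 1)$.

The ample divisor $H_Y + \delta_i F$ has square at least $2\delta_i$, and its degree on $\Gamma_i$ is at most $\delta_i(1+b)$.
The Hodge index theorem gives $\Gamma_i^2 \leq \frac12 \delta_i(1+b)^2$.
By adjunction, $2g_i - 2 + k_i \leq \Gamma_i^2 + \alpha_i$. Hence
\[ N_i \leq h_i \leq \Gamma_i^2 + \alpha_i + 1 \leq \big( \tfrac12(1+b)^2 + 2\Lambda_1 + 2 \big)\,\delta_i. \]
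Summing over $i$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:surfaces}]
There is nothing to prove if $\lk(A) = 2$, and the cases $\lk(A) = -\infty$ and $\lk(A) = 1$ are covered by
Theorem \ref{theorem:main}. Suppose that $\lk(A) = 0$ and $\lk(B) \geq 1$.
For large $m$ choose $N_m$ very general points of $B$, and apply Lemma \ref{lemma:manypoints} to their images under $\iota$.
Theorem \ref{theorem:algebraize} gives an algebraic curve $\Gamma \subset B$ through these points with
$H_Y \cdot \overline\Gamma \leq \lambda\Lambda_1 m$ and $h(\widetilde\Gamma) \leq N_m + \Lambda_1$.
By Lemma \ref{lemma:fewpoints},
\[ m^2/4 \leq N_m \leq \lambda\Lambda_1\Lambda_2\, m. \]
The constants do not depend on $m$, so this fails for large $m$.
\end{proof}

\section{Appendix: curves through very general points}

The following is a logarithmic form of the standard fact that a rational curve through a very general point is free
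\cite[II.3.11]{Ko1}. We include the proof because we need it in all genera and for several points.

\begin{lemma} \label{lemma:general}
For each $N$ there is a countable union of proper closed subsets of $A^N$
such that every $(p_1,\dots,p_N)$ outside it has the following property.
Let $u : S \to X$ be an algebraic curve with connected domain of genus $g$, and let $P$ be its set of $k$ ends.
Let $I \subset \{1,\dots,N\}$ be nonempty, and let $z_a \in S$, for $a \in I$, be distinct points with $u(z_a) = p_a$. Put
\[ \cN = \mathrm{coker}\Big( du : T_S\big(-P - \textstyle\sum_a z_a\big) \to u^*T_X(-\log D) \Big). \]
Then the evaluation map $H^0(S,\cN) \to \bigoplus_{a \in I} T_{p_a}X$ is onto.
The quotient $\overline\cN$ of $\cN$ by its torsion is a vector bundle of rank $n-1$ with
\[ \deg\overline\cN \leq 2g - 2 + k - (K_X + D) \cdot u, \]
and its sections surject onto the direct sum of its fibres at the points $z_a$.
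\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:general}]
The map defining $\cN$ vanishes at $z_a$, so the fibre of $\cN$ there is $T_{p_a}X$.
By the theory of Hilbert schemes, all curves with marked points $(z_a)_{a \in I}$ mapping to $A$ occur in countably many families
\[ V \longleftarrow \Sigma \stackrel{U}{\longrightarrow} X. \]
After stratifying and changing base, we may assume that $V$ is smooth,
and that the ends and the points $z_a$ are given by disjoint sections.
By generic smoothness, the critical values of the evaluation map $V \to A^I$ lie in a proper closed subset.
We exclude the preimages in $A^N$ of all these subsets.

The divisor $U^*D$ is supported on the sections given by the ends.
So $dU$ sends vector fields tangent to all the sections to sections of $U^*T_X(-\log D)$.
A tangent vector to $V$ lifts, locally along the fibre $S$, to a vector field tangent to the sections.
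The lift is unique up to $T_S(-P - \sum_a z_a)$, so applying $dU$ gives a global section of $\cN$.
Its value at $z_a$ is the derivative of the evaluation map at $z_a$. This proves the first assertion.

The fibres of $\overline\cN$ are quotients of those of $\cN$, which gives the last assertion.
The kernel of $u^*T_X(-\log D) \to \overline\cN$ is a line bundle containing $T_S(-P)$, which gives the degree bound.
\end{proof}

\end{document}
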